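\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}

\title{Optimal regularity of level set flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The level set formulation of mean curvature flow produces Lipschitz solutions. We determine how much more is true when the initial function is smooth. In the plane, every solution is $C^1$, and generically a saddle point rules out $C^{1,\alpha}$. In every higher dimension, an open set of smooth data loses differentiability at once. The planar result rests on a delayed regularity theorem: if two nested closed curves bound an annulus of area $A$, then each controls the other after time $A/\pi$. This also shows that the level set flow of an arbitrary planar continuum becomes smooth instantly.
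\end{abstract}
\maketitle

\section{Introduction}

A family of hypersurfaces in $\R^{n+1}$ is a mean curvature flow (MCF) if its normal velocity equals its mean curvature vector. When $n=1$, it is also called a curve shortening flow (CSF). Osher-Sethian \cite{OS} proposed to move all level sets of a function at once by solving
\begin{equation}\label{eq:LSF}
\partial_tf=|\nabla f|\dv\left(\frac{\nabla f}{|\nabla f|}\right),\qquad f(\cdot,0)=f_0 .
\end{equation}
Evans-Spruck \cite{ES} and Chen-Giga-Goto \cite{CGG} proved that \eqref{eq:LSF} has a unique viscosity solution, the level set flow (LSF), and that Lipschitz bounds are preserved.

A mean convex hypersurface gives a special solution $u(x)-t$, where $u$ is the arrival time, and much is known about $u$. It is $C^2$ for convex hypersurfaces, by Huisken \cite{H1}. Colding-Minicozzi \cite{CM1,CM2} showed that it is always twice differentiable, and characterized when it is $C^2$. For $n\geq2$, Sesum \cite{Se} found convex examples that are not $C^3$, and Sun-Xue \cite{SX} proved that this failure is generic among flows with a single spherical singularity. The sharp H\"older exponents in the convex case were recently found by Huang-Zhu \cite{HZ}.

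Far less is known about general solutions. Equation \eqref{eq:LSF} is the case $p=1$ of the normalized $p$-Laplace evolution, for which Jin-Silvestre \cite{JS} proved interior $C^{1,\alpha}$ estimates when $1<p<\infty$. For $p=1$ every function of one coordinate is stationary, so any regularity must be inherited from the data. Ilmanen \cite{I} showed that $C^2$ regularity can be lost. To our knowledge, it has not been decided in any dimension whether smooth data give $C^1$ solutions.

Our main theorem answers this question in all dimensions. Let $\cF$ be the space of smooth functions $f_0:\R^{n+1}\to\R$ with $f_0(x)\to+\infty$ as $|x|\to\infty$, equipped with the Whitney topology.

\begin{theorem}\label{thm:main}
Let $f$ denote the LSF starting from $f_0\in\cF$.
\begin{enumerate}
\item If $n=1$, then $f(\cdot,t)$ is $C^1$ for every $f_0$ and every $t>0$, and $\nabla f$ is continuous on $\R^2\times(0,\infty)$.
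\item If $n\geq2$, there is a nonempty open set of $f_0$ such that, for all small $t>0$, the function $f(\cdot,t)$ fails to be differentiable on a set of positive $\cH^n$-measure.
\end{enumerate}
\end{theorem}

Thus the Lipschitz regularity of \cite{ES,CGG} cannot be improved to $C^1$ for $n\geq2$, even after perturbing the data. In the plane it always can, with no assumption on the critical points of $f_0$. The next theorem shows that $C^1$ is the optimal conclusion there. As in \cite{SX}, low regularity is the typical behavior.

\begin{theorem}\label{thm:generic}
Let $n=1$, and let $f_0$ belong to the open and dense set of Morse functions in $\cF$. If $f_0$ has more than one critical point, then for all small $t>0$ the modulus of continuity of $\nabla f(\cdot,t)$ on some disc is at least $c(t)/|\log r|$ for small $r$, with $c(t)>0$. In particular, $f(\cdot,t)$ is $C^1$ but not $C^{1,\alpha}$ for any $\alpha>0$.
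\end{theorem}

A critical level of a smooth function can be any compact set, so Theorem \ref{thm:main} requires an understanding of the flow of arbitrary compact sets. Lauer \cite{La} proved instant smoothing for locally connected planar continua. Lam-Lauer \cite{LL} treated the topologist's sine curve, which is not locally connected. We remove all hypotheses.

\begin{theorem}\label{thm:continuum}
Let $K\subset\R^2$ be compact and connected. For every $t>0$, its level set flow $K_t$ is empty, a point, a smooth Jordan curve, or a compact domain bounded by finitely many disjoint smooth Jordan curves.
\end{theorem}

All our planar results follow from one estimate. Sobnack-Topping \cite{ST} proposed the principle that, if two curves bound a region of area $A$, then the regularity of one should control that of the other from time $A/\pi$ on. They proved several instances of it, and showed that no estimate can hold earlier. We establish the principle for arbitrary nested closed curves. For a smooth Jordan curve $\Gamma$, let $\cN(\Gamma,A)$ be the set of smooth Jordan curves that bound, together with $\Gamma$, an annulus of area at most $A$.

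\begin{theorem}[The delayed regularity theorem]\label{thm:delay}
Suppose the CSF of $\Gamma$ becomes extinct at time $T$, and $A/\pi<t<T-A/(2\pi)$. Then $\{\gamma_t:\gamma\in\cN(\Gamma,A)\}$ is precompact in the space of smooth Jordan curves. In particular, the length of $\gamma_t$, its curvature and all derivatives of its curvature are bounded in terms of $\Gamma$, $A$ and $t$ only.
\end{theorem}

The upper bound on $t$ only keeps $\gamma_t$ away from extinction. Nothing is assumed about the length, diameter or winding of $\gamma$.

We point out what is not settled here. The examples in Theorem \ref{thm:main}(2) come from a saddle point of $f_0$. We do not know whether differentiability can be lost on a level set that initially contains no critical point.

\subsection*{Idea of proof}
Along a smoothly evolving level set, $\phi=1/|\nabla f|$ solves the linearized MCF equation. Near a saddle of $f_0$ it is initially of size $1/|x|$. This is not integrable on a curve, but it is integrable on a hypersurface of dimension $n\geq2$, which explains the dichotomy in Theorem \ref{thm:main}.

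In the plane $\int\phi\,ds$ is conserved, and it tends to infinity for level curves that approach a critical point. A Harnack inequality then forces $\nabla f\to0$ along the whole curve, provided that its length is bounded. Level curves of a smooth function can be arbitrarily long, so this is the main difficulty. However, they are nested, and we can apply Theorem \ref{thm:delay}.

The proof of Theorem \ref{thm:delay} has two steps. First, we maximize area minus a large multiple of relative perimeter among the pieces that can be cut off by short arcs. The maximum is at most $A$, and it decreases at rate at least $\pi$ until it vanishes. Second, we show that a chord of length $d$ then cuts off area $O(d^3)$, which bounds the inscribed radius from below. These arguments are in the tradition of the isoperimetric estimates of Hamilton \cite{Ha} and Andrews-Bryan \cite{AB}, and of Huisken's distance comparison \cite{H2}. Those estimates propagate a bound on the initial curve, while here the bound has to be created.

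In higher dimensions we use a saddle whose zero level is a wide double cone. Such cones fatten, as is known from Angenent-Chopp-Ilmanen \cite{ACI}. On the two-sheeted side we bound $\phi$ by the mean curvature. The gradient therefore stays away from zero up to the boundary of the fat region, where $f$ has a corner.

Section \ref{S:prelim} collects the standard facts that we use. Theorem \ref{thm:delay} is proved in Section \ref{S:delay}, and the other planar results in Section \ref{S:plane}. Section \ref{S:corner} treats higher dimensions. Two appendices contain the variation formulas and the Harnack inequality.

\section{Level set flow and Jacobi fields}\label{S:prelim}

For continuous $f_0\to+\infty$, the LSF $f$ is defined by requiring that $\min\{f,N\}$ be the viscosity solution with data $\min\{f_0,N\}$ for all $N$. The level set flow of a compact set $K$ is $K_t=\{f(\cdot,t)=0\}$, where $f_0=\dist(\cdot,K)$. We use the following known facts.

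\smallskip
\noindent(F1) (\cite{ES,CGG}) The function $f$ is continuous, and it is locally Lipschitz in $x$ if $f_0$ is. The sets $\{f(\cdot,t)=c\}$ and $\{f(\cdot,t)\leq c\}$ are the level set flows of the corresponding initial sets. Level set flow preserves inclusions and disjointness, and a finite disjoint union of compact sets evolves piece by piece. For smooth closed hypersurfaces, and for the domains they bound, it agrees with the classical flow.

\smallskip
\noindent(F2) (Barriers, see \cite{ES,HW}) Let $N_t$, $t\in[t_0,t_1]$, be a continuous family of compact regions with $f>c$ on $N_{t_0}$. Suppose that at each point of $\partial N_t$, either $f>c$, or the family is smooth and its outward velocity is strictly less than the outward component of its mean curvature vector. Then $f>c$ on every $N_t$.

\smallskip
\noindent(F3) (\cite{EH}) Suppose that every point of a closed immersed hypersurface has a neighborhood which is a graph with gradient at most $1$ over a ball of radius $r$ centered at that point's projection. Then its MCF is smooth up to a time $t_0(n,r)$, and the second fundamental form satisfies $|\nabla^j\II|\leq C_jt^{-(j+1)/2}$. Uniform smooth bounds on the initial hypersurface in an open set persist, up to $t=0$, on smaller sets.

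\smallskip
\noindent(F4) (\cite{GH,Gr}) The CSF $\gamma_t$ of a smooth Jordan curve is embedded, and it is real analytic for $t>0$. The enclosed area decreases at rate $2\pi$, and the flow is smooth until this area vanishes, at a time $T(\gamma)$. It shrinks to a round point, so its length satisfies $L(\gamma_t)^2/(T(\gamma)-t)\to8\pi^2$. Before $T(\gamma)$ it depends smoothly on $\gamma$.

\begin{lemma}\label{lem:Jacobi}
Let $\Sigma^c\subset\{f_0=c\}$, for $c$ in an open interval, be a smooth family of closed hypersurfaces on which $\nabla f_0\neq0$. As long as their MCFs are smooth, they sweep out an open set on which $f$ is smooth and $\nabla f\neq0$. Along each of them, $\phi=1/|\nabla f|$ solves
\begin{equation}\label{eq:Jacobi}
\partial_t\phi=\Delta\phi+|\II|^2\phi .
\end{equation}
\end{lemma}

\begin{proof}
The normal variation $\phi$ of $\Sigma^c_t$ with respect to $c$ solves \eqref{eq:Jacobi}. It equals $1/|\nabla f_0|$ initially, so it stays positive. Hence the $\Sigma^c_t$ form a smooth foliation, and $f=c$ on $\Sigma_t^c$ by (F1).
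\end{proof}

We also record the form in which we apply the maximum principle.

\begin{lemma}\label{lem:ODE}
Let $g$ be upper semicontinuous on $[t_0,t_1]$, and let $b\in\R$, $\mu>0$. Suppose that whenever $t>t_0$ and $g(t)>b$, there is a $C^1$ function $V\leq g$ on an interval ending at $t$, with $V(t)=g(t)$ and $V'(t)\leq-\mu$. If $g(t_1)>b$, then $g(t_0)\geq g(t_1)+\mu(t_1-t_0)$.
\end{lemma}

\begin{proof}
For $0<\mu'<\mu$, the set $\{t:g(t)\geq g(t_1)+\mu'(t_1-t)\}$ is closed and contains $t_1$. By the hypothesis, its least element cannot exceed $t_0$.
\end{proof}

\section{Delayed regularity}\label{S:delay}

In this section we prove Theorem \ref{thm:delay}. Fix $\Gamma$, $A$, a time $t_*$ with $A/\pi<t_*<T-A/(2\pi)$, and $\gamma\in\cN(\Gamma,A)$. On $[0,t_*]$ the two flows are smooth and disjoint, and the area between them is constant.

Let $D_t$ be the component of $\R^2\setminus\gamma_t$ that contains $\Gamma_t$, and let $E_t$ be the component of $\R^2\setminus\Gamma_t$ contained in $D_t$. These are either both interiors or both exteriors, and
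\[
|D_t\setminus E_t|\leq A.
\]
For $P\subset D_t$, let $\Per(P)$ be its perimeter relative to $D_t$, so that $\gamma_t$ is not counted. The relative isoperimetric inequality in the smooth domains $E_t$ gives $C_0=C_0(\Gamma,t_*)$ such that
\begin{equation}\label{eq:iso}
\min\{|P\cap E_t|,|E_t\setminus P|\}\leq C_0\Per(P)^2 .
\end{equation}
Choose $\delta,d_0\in(0,1)$ with $|E_t|>2\delta$ on $[0,t_*]$ and $C_0d_0^2\leq\delta/2$. Put
\[
\lambda=\max\{1,\ C_0,\ (A+\delta)/d_0\}.
\]
These constants do not depend on $\gamma$.

We call $P\subset D_t$ \emph{small} if $|P\cap E_t|\leq\delta$. A small set satisfies $|P|\leq A+\delta$ and $|P\cap E_t|\leq C_0\Per(P)^2$. A \emph{crosscut} is a simple arc in $D_t$ joining two distinct points of $\gamma_t$, and a \emph{chord} is a straight crosscut. By \eqref{eq:iso}, exactly one of the two sides of a crosscut of length at most $d_0$ is small. We call it the \emph{cap} of the crosscut. It has finite area, so it is a bounded Jordan domain.

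\begin{lemma}\label{lem:caps}
Consider finitely many crosscuts with disjoint interiors and total length at most $d_0$. Any two of their caps are nested or disjoint. If a small set $P$ is a union of components of the complement of the crosscuts in $D_t$, then $P$ lies in the union of the caps.
\end{lemma}

\begin{proof}
The union of the caps meets $E_t$ in area at most $C_0d_0^2\leq\delta/2$. In particular two caps cannot together fill $D_t$, so they are nested or disjoint. What remains after removing the closed caps is therefore a single component. It is not small, so it is not part of $P$.
\end{proof}

The first step is where the time $A/\pi$ appears.

\begin{proposition}\label{prop:linear}
If $A/\pi\leq t\leq t_*$, then every small set $P\subset D_t$ satisfies $|P|\leq\lambda\Per(P)$.
\end{proposition}

\begin{proof}
Define
\[
S(t)=\sup\{|P|-\lambda\Per(P):P\subset D_t\text{ small}\}\geq0 .
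\]
A competitor with nonnegative value has $\Per(P)\leq(A+\delta)/\lambda\leq d_0$. Hence
\[
|P\cap E_t|\leq C_0\Per(P)^2\leq\min\{\delta/2,\ \lambda\Per(P)\}.
\]
This shows that $S\leq A$, and that the smallness constraint is not active.

We may restrict to competitors in a fixed disc. Indeed, suppose $D_t$ is unbounded, and take $R\geq1$ with both flows inside $B_R$. Since $\Per(P)<1$ and $|P\setminus B_R|<1$, some circle of radius between $R$ and $R+1$ misses $P$. The part of $P$ outside this circle has nonpositive value by the isoperimetric inequality, and can be dropped. By compactness of sets of finite perimeter, the supremum is attained and $S$ is upper semicontinuous.

Suppose $S(t)>0$, and let $P$ be a maximizer. By the regularity theory for this free boundary problem (see \cite{Gru,AB}), its relative boundary consists of finitely many disjoint circular arcs of radius $\lambda$. The set $P$ is convex along them, and they meet $\gamma_t$ orthogonally. Full circles are too long to occur. The union of the caps of these arcs is small, contains $P$ by Lemma \ref{lem:caps}, and has no larger perimeter. By maximality, $P$ is a nonempty disjoint union of caps.

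At nearby times, cut the domain along the same circles. By Lemma \ref{lem:arc}, applied to each cap, the value $V$ of these competitors satisfies $V'(t)\leq-\pi$. Lemma \ref{lem:ODE} now gives $A\geq S(0)\geq S(t)+\pi t$. Hence $t<A/\pi$.
\end{proof}

The second step improves this linear bound to a cubic one.

\begin{proposition}\label{prop:cubic}
If $A/\pi<t\leq t_*$, then the cap of any chord of length $d\leq d_0$ has area at most $K(t)d^3$, where
\[
K(t)=\max\left\{\frac{4\lambda}{d_0^2},\ \frac{16\lambda^3}{(t-A/\pi)^2}\right\}.
\]
\end{proposition}

\begin{proof}
Fix $\eta>0$, and put $\psi(d)=d^3+\eta d$ and $k_0=4\lambda/d_0^2$. For $t\in[A/\pi,t_*]$, let
\[
k(t)=\sup\frac{|P|}{\psi(d)} .
\]
Here the supremum is over all segments $\sigma\subset\R^2$ of length $d\in(0,d_0]$, and all small sets $P$ that are unions of components of $D_t\setminus\sigma$. Proposition \ref{prop:linear} gives $|P|\leq\lambda d$.

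If a ratio exceeds $k_0$, then $d<d_0/2$. Also $d$ is then bounded below in terms of $\gamma$ and $\eta$, because the relative isoperimetric inequality in $D_t$ gives $|P|\leq C(\gamma)d^2$ for small $d$. By compactness, $\max\{k,k_0\}$ is upper semicontinuous, and $k(t)$ is attained when it exceeds $k_0$. Suppose $k=k(t)>k_0$, and let $(\sigma,P)$ be a maximizer.

\emph{The segment is a chord, and $P$ is its cap.} Since $\gamma_t$ is analytic, $\sigma$ contains finitely many chords, of lengths $d_j$. The other pieces of $\sigma\cap D_t$ have a free end and do not separate. By Lemma \ref{lem:caps},
\[
k\psi(d)=|P|\leq k\sum_j\psi(d_j)\leq k\psi(d).
\]
As $\psi$ is increasing and strictly superadditive, equality forces the claim.

\emph{The chord is transverse to $\gamma_t$.} Let $p,q$ be its endpoints, and suppose it is tangent at $p$. Move $p$ along $\gamma_t$ a distance $s$ in the direction of $q$, to a point $p_s$. The arc $pp_s$ and the segments $p_sq$ and $qp$ form a closed curve. Let $W$ be the set of points of $D_t$ around which it has odd winding number. Then $|W|=O(s^2)$. Up to a null set, the symmetric difference of $P$ and $W$ is a union of components of $D_t\setminus p_sq$, and it is small. Since $|p_s-q|=d-s+O(s^2)$, the ratio increases, which is a contradiction.

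\emph{The differential inequality.} Nearby pairs of points, at nearby times, now span chords whose cap area $a$ is a smooth function. At time $t$, the function $a-k\psi(d)$ has a local maximum at $(p,q)$. By Lemma \ref{lem:chord}, both interior angles of the cap equal the same $\alpha\in(0,\pi/2)$, where
\begin{equation}\label{eq:angle}
\tan\alpha=2k\psi'(d)/d=6kd+2k\eta/d .
\end{equation}
In particular $k\psi''(d)=6kd\leq\tan\alpha$. Let $V$ be the ratio $a/\psi(d)$ as $p$ and $q$ follow the flow. The same lemma gives
\[
\psi(d)V'(t)\leq4k\psi''(d)\cos^2\alpha-\sin2\alpha-2\alpha\leq-(2\alpha-\sin2\alpha).
\]

If $\alpha\leq\pi/4$, then $2\alpha-\sin2\alpha\geq\frac43\sin^3\alpha\geq\frac13\tan^3\alpha$. Moreover \eqref{eq:angle} gives
\[
\psi(d)\leq\frac{d^2\tan\alpha}{2k}\leq\frac{\tan^3\alpha}{72k^3}.
\]
If $\alpha\geq\pi/4$, then $2\alpha-\sin2\alpha\geq1/2$. Moreover $kd^3\leq k\psi(d)\leq\lambda d$ gives $\psi(d)\leq(\lambda/k)^{3/2}$. Since $k,\lambda\geq1$, in both cases
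\[
V'(t)\leq-\tfrac12(k/\lambda)^{3/2}.
\]

Apply Lemma \ref{lem:ODE} on $[A/\pi,t]$ to the negative function $g=-\max\{k,k_0\}^{-1/2}$, with $b=-k_0^{-1/2}$ and $\mu=\frac14\lambda^{-3/2}$. It shows that either $k(t)\leq k_0$ or $k(t)^{-1/2}\geq\mu(t-A/\pi)$. Thus $k(t)\leq K(t)$, and we let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:delay}]
We first bound the length. Fix $t_1\in(A/\pi,t_*)$ and write $K=K(t_1)$. For $p\in\gamma_{t_1}$, let $\rho$ be the radius of the largest disc in $D_{t_1}$ tangent at $p$, and suppose $\rho<d_0/2$. Either the disc touches the curve at a second point $q$, or the curvature at $p$ is $1/\rho$.

In the first case, each side of the chord $pq$ contains a circular segment of area at least $|p-q|^3/(12\rho)$. In the second case, short chords at $p$ have $a/d^3\to1/(12\rho)$. Either way, Proposition \ref{prop:cubic} gives $\rho\geq1/(12K)$.

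So $\rho\geq\rho_0:=\min\{d_0/2,1/(12K)\}$ at every point. The normal segments of length $\rho_0/2$ pointing into $D_{t_1}$ are then disjoint, and the normal exponential map has Jacobian at least $1/2$ on them. Every point of these segments lies in $D_{t_1}\setminus E_{t_1}$ or within distance $1$ of $\Gamma_{t_1}$. Hence
\begin{equation}\label{eq:length}
\tfrac14\rho_0L(\gamma_{t_1})\leq A+|\{x:\dist(x,\Gamma_{t_1})\leq1\}| .
\end{equation}

Now take a sequence $\gamma^i\in\cN(\Gamma,A)$, and fix $t_2\in(t_1,t_*)$. On $[t_1,t_*]$ the curves have bounded length and stay in a bounded set, and their enclosed areas are bounded below. Since $\frac{d}{dt}L=-\int\kappa^2ds$, there are times $\tau_i\in[t_1,t_2]$ at which $\int\kappa^2ds$ is uniformly bounded. At these times (F3) applies with a uniform radius. So a subsequence converges smoothly, on some open subinterval of $(t_1,t_*)$, to a CSF of closed immersed curves.

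The limit is embedded. Indeed, where two of its branches meet, they are ordered graphs, being limits of disjoint ones. By the strong maximum principle they coincide locally. The limit curve is therefore a covering of a Jordan curve, and the covering has degree one because the turning number is $\pm1$. Its extinction time is at least $T-A/(2\pi)>t_*$. By (F4), the smooth convergence persists up to time $t_*$.
\end{proof}

We will use the theorem in the following form.

\begin{corollary}\label{cor:nested}
Let $\gamma^i$ be smooth Jordan curves such that either each lies inside the next, or each lies outside the next. Suppose $T(\gamma^i)\to T\in(0,\infty)$. Then there is a smooth embedded CSF $\Gamma_t$, $0<t<T$, with extinction time $T$, such that $\gamma^i_t\to\Gamma_t$ smoothly for every $t\in(0,T)$.
\end{corollary}

\begin{proof}
Given $t\in(0,T)$, choose $A>0$ with $A/\pi<t<T-A/\pi$. For $j$ large, all later curves belong to $\cN(\gamma^j,A)$, and $t<T(\gamma^j)-A/(2\pi)$. So $\{\gamma_t^i\}_{i>j}$ is precompact, and the limit is unique because the curves are nested. By (F4), the limits form a CSF with extinction time $T$.
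\end{proof}

\section{Regularity in the plane}\label{S:plane}

Throughout this section $n=1$. We begin with the flow of a single set.

\begin{proof}[Proof of Theorem \ref{thm:continuum}]
Let $U_1,U_2,\dots$ be the bounded components of $\R^2\setminus K$, and let $\widehat K$ be their union with $K$. Since $K$ is connected, the Riemann mapping theorem gives smooth Jordan domains $U^i_j\Subset U_j^{i+1}$ exhausting $U_j$, and $\Omega^i\Supset\Omega^{i+1}$ with intersection $\widehat K$. The smooth compact domains
\[
K^i=\overline{\Omega^i}\setminus\bigcup_{j\leq i}U^i_j
\]
decrease to $K$. For each $c>0$, they eventually lie in $\{\dist(\cdot,K)\leq c\}$. So (F1) gives $K_t=\bigcap_iK^i_t$.

Put $T=|\widehat K|/(2\pi)$. If $t>T$, then $K_t$ is empty. If $0<t<T$, Corollary \ref{cor:nested} shows that the evolutions of $\overline{\Omega^i}$ decrease to a closed smooth Jordan domain. Likewise, the evolutions of $U^i_j$ increase to an open smooth Jordan domain if $|U_j|>2\pi t$, and they are empty otherwise. Only finitely many $j$ satisfy $|U_j|>2\pi t$.

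Thus $K_t$ is a closed smooth Jordan domain with finitely many open ones removed. The boundary curves move by CSF and do not cross. By the strong maximum principle, any two are disjoint or equal. Equality can only hold between the outer curve and the boundary of a hole, and then $K_t$ is that curve.

Finally, $K_T$ lies in the convex hull of the outer curve at every earlier positive time. That curve shrinks to a point.
\end{proof}

Now let $f_0\in\cF$. A \emph{regular curve} is a connected component of a level set of $f_0$ that contains no critical point. It is a smooth Jordan curve, and it has a neighborhood foliated by regular curves. Its \emph{mass} is
\[
m(\gamma)=\int_\gamma\frac{ds}{|\nabla f_0|}.
\]
By Lemmas \ref{lem:Jacobi} and \ref{lem:Harnack}, for $0\leq t'<t<T(\gamma)$ we have
\begin{equation}\label{eq:gradient}
\frac1{|\nabla f(\cdot,t)|}\geq\frac{m(\gamma)}{\sqrt{4\pi(t-t')}}\exp\left(-\frac{L(\gamma_{t'})^2}{4(t-t')}\right)\quad\text{on }\gamma_t .
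\end{equation}
Let $\cU$ be the union of the sets $\gamma_t\times\{t\}$, over all regular curves $\gamma$ and all $0<t<T(\gamma)$. By Lemma \ref{lem:Jacobi}, $\cU$ is open and $f$ is smooth on it.

\begin{proposition}\label{prop:vanish}
If $(x_i,t_i)\in\cU$ converge to $(x,t)\notin\cU$ with $t>0$, then $\nabla f(x_i,t_i)\to0$.
\end{proposition}

\begin{proof}
It suffices to prove this along a subsequence. Let $x_i\in\gamma^i_{t_i}$. The values $f(x_i,t_i)$ are bounded, so the regular curves $\gamma^i$ lie in a fixed disc. They enclose area at least $2\pi t_i$. Hence their lengths are at least some $\ell>0$, and their masses are at least some $m_0>0$.

Any two of these curves are equal or disjoint, and only boundedly many can have pairwise disjoint interiors. By Ramsey's theorem, we may assume that the sequence is constant, or is nested as in Corollary \ref{cor:nested}. In either case $T(\gamma^i)\to T\geq t$, and $\gamma^i_{t'}\to\Gamma_{t'}$ smoothly for $0<t'<T$. There are three cases.

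\emph{Case 1: $T=t$.} For every $t'\in(0,T)$, \eqref{eq:gradient} gives
\[
\liminf_{i\to\infty}\frac1{|\nabla f(x_i,t_i)|}\geq\frac{m_0}{\sqrt{4\pi(T-t')}}\exp\left(-\frac{L(\Gamma_{t'})^2}{4(T-t')}\right).
\]
By (F4), the right side tends to infinity as $t'\to T$.

\emph{Case 2: $T>t$ and $m(\gamma^i)\to\infty$.} The lengths $L(\gamma^i_{t/2})$ are bounded, so the claim follows from \eqref{eq:gradient} with $t'=t/2$.

\emph{Case 3: $T>t$ and $m(\gamma^i)$ is bounded.} We show that this cannot happen. Let $M$ bound $|D^2f_0|$ on the disc, and let $\eps_i=\min_{\gamma^i}|\nabla f_0|$. Then
\[
m(\gamma^i)\geq\int_0^\ell\frac{ds}{\eps_i+Ms},
\]
so the $\eps_i$ are bounded below. The lengths of $\gamma^i$ are at most $m(\gamma^i)\sup|\nabla f_0|$, so they are bounded. Thus the $\gamma^i$ are closed orbits, with bounded periods, of the unit vector field tangent to the level sets, and they avoid a neighborhood of the critical set. A subsequence therefore converges smoothly to a regular curve $\gamma$. Then $T(\gamma)=T>t$ and $x\in\gamma_t$, contradicting $(x,t)\notin\cU$.
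\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Define $G=\nabla f$ on $\cU$ and $G=0$ elsewhere. By Proposition \ref{prop:vanish}, $G$ is continuous on $\R^2\times(0,\infty)$.

Fix $t>0$, and let $Z=\{x:(x,t)\notin\cU\}$. If $c$ is a regular value of $f_0$, then $\{f_0=c\}$ is a finite union of regular curves. By (F1) and (F4), $Z\cap\{f(\cdot,t)=c\}$ consists of finitely many extinction points. Sard's theorem and the coarea formula for the locally Lipschitz function $f(\cdot,t)$ give $\int_Z|\nabla f|=0$. So $\nabla f(\cdot,t)=G(\cdot,t)$ almost everywhere. A locally Lipschitz function with a continuous weak gradient is $C^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
A Morse function in $\cF$ with more than one critical point has a saddle. We may assume that its value is $0$. The component of $\{f_0=0\}$ through it is a finite graph, all of whose vertices are saddles of valence four. Let $U$ be a bounded face of this graph.

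A collar of $\partial U$ in $U$ is foliated by regular curves $\gamma^c$, on which $|f_0|=c$, and their interiors exhaust $U$ as $c\downarrow0$. By the Morse lemma, $m(\gamma^c)\to\infty$, and the area between $\gamma^c$ and $\partial U$ is at most $Cc\log(1/c)$.

Fix $0<t<|U|/(2\pi)$, and let $\Gamma_t$ be the limit of $\gamma^c_t$ given by Corollary \ref{cor:nested}. Then $f=0$ on $\Gamma_t$, and $\nabla f=0$ there by \eqref{eq:gradient} and continuity. The area between $\gamma^c_t$ and $\Gamma_t$ equals the area between $\gamma^c$ and $\partial U$. Since $\Gamma_t$ is smooth, some point of $\gamma^c_t$ lies within distance
\[
r=C(t)\,c\log(1/c)
\]
of $\Gamma_t$. At that point $|f|=c$. So the modulus of continuity $\omega$ of $\nabla f(\cdot,t)$ satisfies $c\leq r\omega(r)$. This holds for all small $c$, and it gives $\omega(r)\geq c(t)/|\log r|$ for all small $r$.
\end{proof}

\section{Loss of differentiability in higher dimensions}\label{S:corner}

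In this section $n\geq2$. We prove the following explicit criterion.

\begin{theorem}[The corner theorem]\label{thm:corner}
Let $p$ be a critical point of $f_0\in\cF$, and suppose that it is the only critical point on its level. Suppose $D^2f_0(p)$ has eigenvalues $\lambda_0>0>-\lambda_1,\dots,-\lambda_n$, with
\[
\lambda_0>16(n+1)^2(n+3)^2\max_{1\leq i\leq n}\lambda_i .
\]
Then for all small $t>0$, $f(\cdot,t)$ fails to be differentiable on a set of positive $\cH^n$-measure.
\end{theorem}

The hypothesis is open in $\cF$. Any $f_0\in\cF$ with a nondegenerate critical point of index $n$, alone on its level, satisfies it after a linear change of variables. So Theorem \ref{thm:main}(2) follows from Theorem \ref{thm:corner}.

Put
\[
b=\frac1{n+1},\qquad\mu=\frac{b}{2(n+3)}.
\]
After normalizing, $p=0$, and in coordinates $(x,z)\in\R^n\times\R$,
\[
f_0=Q+O(|(x,z)|^3),\qquad Q=z^2-\sum_{i=1}^n\eps_i^2x_i^2,\qquad0<\eps_i<\mu/2 .
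\]
Write $\Delta_1f$ for the right side of \eqref{eq:LSF}. On $\{Q\geq0\}\setminus\{0\}$ we have $z^2\geq\sum\eps_i^2x_i^2$, and hence
\begin{equation}\label{eq:cone}
\frac12\Delta_1Q=\frac{\sum(1+\eps_i^2)\eps_i^4x_i^2}{z^2+\sum\eps_i^4x_i^2}-\sum\eps_i^2\leq\max_i\eps_i^2-\sum_i\eps_i^2<0 .
\end{equation}
The last inequality is where $n\geq2$ is used. By homogeneity there are $\rho,\eta>0$ such that, in $\overline{B_\rho}\setminus\{0\}$:
\begin{itemize}
\item $\Delta_1f_0\leq-\eta$ and $|\nabla_xf_0|<|\partial_zf_0|$ on $\{f_0\geq0\}$;
\item $f_0>0$ on $\{|z|\geq\mu|x|\}$, and $f_0<0$ on $\{z=0\}$.
\end{itemize}
Choose $c_0>0$ small, so that the origin is the only critical point in $\{0\leq f_0\leq c_0\}$.

\begin{lemma}\label{lem:lower}
There are $t_0,\theta>0$ such that, for $0<t\leq t_0$, the function $f(\cdot,t)$ is smooth on $\{0<f(\cdot,t)<c_0\}$ and satisfies $|\nabla f|\geq\theta\sqrt t$ there.
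\end{lemma}

\begin{proof}
All constants below are independent of $c\in(0,c_0)$. The closed hypersurface $\Sigma^c=\{f_0=c\}$ is uniformly smooth away from the origin. Near the origin it consists of two graphs over $\{z=0\}$ with gradient at most $1$. By (F3), its flow is smooth on a uniform interval $[0,t_0]$, with $|\II|\leq C/\sqrt t$, and with uniform bounds on all derivatives of $\II$ outside $B_{\rho/4}$. By (F1), $\Sigma^c_t=\{f(\cdot,t)=c\}$, and Lemma \ref{lem:Jacobi} applies.

Let $H$ be the normal velocity of $\Sigma_t^c$ in the direction of increasing $f$. Like $\phi=1/|\nabla f|$, it is annihilated by $\square=\partial_t-\Delta-|\II|^2$. At time zero,
\[
H=-\phi\,\Delta_1f_0\geq\eta\phi\quad\text{in }B_\rho .
\]
After decreasing $t_0$, we may assume that $H\geq h_0>0$ on $\Sigma^c_t\cap(B_{3\rho/4}\setminus B_{\rho/2})$ for $t\leq t_0$.

Let $\zeta$ be a cutoff function equal to $1$ on $B_{\rho/2}$ and supported in $B_{3\rho/4}$, and put
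\[
\Psi=\zeta H+1-\zeta .
\]
In $B_{\rho/2}$ we have $\square\Psi=0$. Outside it, $\Psi\geq\min\{h_0,1\}$ and $|\square\Psi|$ is bounded, so $\square\Psi\geq-M\Psi$ for some $M>0$. At time zero, $\Psi\geq\theta_0\phi$ everywhere for some $\theta_0>0$.

The function $W=\Psi-\theta_0e^{-Mt}\phi$ satisfies $\square W\geq0$ in $B_{\rho/2}$ and $\square W\geq-MW$ outside. By the maximum principle $W\geq0$. Therefore $\phi\leq C\Psi\leq C/\sqrt t$.
\end{proof}

Next we locate the zero level near the origin.

\begin{lemma}\label{lem:fat}
For all small $t>0$:
\begin{enumerate}
\item $f(x,z,t)>0$ if $|x|\leq2\sqrt t$ and $\frac b2\sqrt t\leq|z|\leq\sqrt t$;
\item $f(x,z,t)\geq0$ if $|x|\leq\sqrt t$ and $|z|\leq b\sqrt t$;
\item $f(x,0,t)=0$ if $|x|\leq\sqrt t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $h=\sqrt t/\mu$. The closed ball with center $(0,h)$ and radius $h/\sqrt{1+\mu^2}$ lies in $\{z\geq\mu|x|\}\cap B_\rho\setminus\{0\}$, so $f_0>0$ on it. By (F1), $f(\cdot,t)>0$ on its evolution. This contains $(x,z)$ whenever
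\[
|x|^2+z^2+\mu^2h^2+2nt\leq2hz .
\]
In the given range with $z>0$, the left side is at most $(2n+6)t$, and the right side is at least $bt/\mu=(2n+6)t$. The case $z<0$ is symmetric.

(2) Consider the expanding necks
\[
N_t=\left\{|z|\leq b\sqrt t,\ \ |x|\leq2\sqrt t-\sqrt{b^2t-z^2}\right\}.
\]
By (1), $f>0$ on the two closed flat faces of $N_t$. The rest of $\partial N_t$ is obtained by rotating a half circle of radius $b\sqrt t$, and $|x|\geq\sqrt t$ on it. The outward component of its mean curvature vector is therefore at least
\[
\frac{1}{b\sqrt t}-\frac{n-1}{\sqrt t}=\frac2{\sqrt t}.
\]
Since $N_t=\sqrt t\,N_1$ and $N_1\subset B_3$, its outward velocity is at most $3/(2\sqrt t)$. Given $c>0$, we have $f>-c$ on $N_t$ for very small $t$, by continuity. By (F2) this persists. Letting $c\to0$, we get $f\geq0$ on $N_t$.

(3) For small $t$, $f<0$ on the boundary of the disc $\{z=0,\ |x|\leq\rho/2\}$. The disc is a stationary MCF, and it is initially disjoint from $\Sigma^c$ for $0<c<c_0$. By the classical avoidance principle, it stays disjoint from $\Sigma^c_t$. Hence $f\leq0$ on the disc, and (2) gives equality for $|x|\leq\sqrt t$.
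\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:corner}]
Fix a small $t>0$. For $|x|<\sqrt t$, let $z(x)$ be the largest zero of $f(x,\cdot,t)$ in $[0,\frac b2\sqrt t]$, and put $X=(x,z(x))$. By Lemma \ref{lem:fat}, $X$ is a local minimum of $f(\cdot,t)$, and it is a limit of points where $f(\cdot,t)>0$. Following the gradient flow upward from these points and using Lemma \ref{lem:lower}, we get
\[
\max_{\overline{B_r(X)}}f(\cdot,t)\geq\theta\sqrt t\,r\qquad\text{for all small }r .
\]
A function that is differentiable at a local minimum cannot grow linearly there. So $f(\cdot,t)$ is not differentiable at $X$. The set of these points projects onto the ball $\{|x|<\sqrt t\}$, so it has positive $\cH^n$-measure.
\end{proof}

\appendix
\section{Variations of a cap}\label{A:caps}

We use the notation of Section \ref{S:delay}. The curvature $\kappa$ of $\gamma_t$ is positive where $D_t$ is convex, so $\gamma_t$ moves into $D_t$ with speed $\kappa$. We write $\vec\kappa$ for the curvature vector.

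\begin{lemma}\label{lem:arc}
Let $P$ be the cap of a circular arc of radius $\lambda$ that meets $\gamma_t$ orthogonally at $p$ and $q$, with $P$ convex along the arc. Suppose $P$ maximizes $|P|-\lambda\Per(P)$ under small deformations of the arc. Let $V$ be the value of this functional on the cap cut off by the same circle at nearby times. Then $V'(t)\leq-\pi$.
\end{lemma}

\begin{proof}
Let $\ell$ be the length of the arc. By Gauss-Bonnet,
\[
\frac{d}{dt}|P|=-\int_{\partial P\cap\gamma_t}\kappa\,ds=-\pi+\frac\ell\lambda .
\]
By orthogonality, $\frac{d}{dt}\ell=-\kappa(p)-\kappa(q)$. The second variation of $\Per(P)-|P|/\lambda$, for a deformation of the arc with normal speed $v$ and endpoints on $\gamma_t$, is
\[
\int(v_s^2-\lambda^{-2}v^2)\,ds-\kappa(p)v(p)^2-\kappa(q)v(q)^2\geq0 .
\]
Taking $v=1$ gives $\kappa(p)+\kappa(q)\leq-\ell/\lambda^2$. Hence
\[
V'(t)=-\pi+\ell/\lambda+\lambda\big(\kappa(p)+\kappa(q)\big)\leq-\pi.\qedhere
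\]
\end{proof}

\begin{lemma}\label{lem:chord}
Let $pq$ be a chord transverse to $\gamma_t$, with length $d$ and cap area $a$. Let $\Phi$ be smooth with $\Phi'>0$, and suppose $a-\Phi(d)$ has a local maximum at $(p,q)$. Then both interior angles of the cap equal the angle $\alpha\in(0,\pi/2)$ with $\tan\alpha=2\Phi'(d)/d$. As $p$ and $q$ follow the flow,
\[
\partial_t\big(a-\Phi(d)\big)\leq4\Phi''(d)\cos^2\alpha-\sin2\alpha-2\alpha .
\]
\end{lemma}

\begin{proof}
Let $e=(q-p)/d$, let $N$ be the unit normal of the chord pointing out of the cap, and let $J$ be the rotation with $Je=N$. Let $\alpha,\beta\in(0,\pi)$ be the interior angles at $p,q$. Move the endpoints along $\gamma_t$ with unit speed, away from the cap. Then
\[
p'=-\cos\alpha\,e+\sin\alpha\,N,\qquad q'=\cos\beta\,e+\sin\beta\,N .
\]
For any motion of the endpoints along $\gamma_t$,
\[
d'=\langle q'-p',e\rangle,\qquad a'=\tfrac12\langle p'+q',J(q-p)\rangle .
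\]
Moving only $p$ gives $\frac d2\sin\alpha=\Phi'(d)\cos\alpha$. Moving only $q$ gives the same equation for $\beta$. This proves the first claim.

Now move both endpoints. Then $p''=\vec\kappa(p)$ and $q''=\vec\kappa(q)$, while $q'-p'=2\cos\alpha\,e$ and $p'+q'=2\sin\alpha\,N$. Hence
\[
d'=2\cos\alpha,\qquad d''=\langle\vec\kappa(q)-\vec\kappa(p),e\rangle=\partial_td,
\]
\[
a''=\tfrac d2\langle\vec\kappa(p)+\vec\kappa(q),N\rangle+\sin2\alpha .
\]
By Gauss-Bonnet, the curved side of the cap has total curvature $2\alpha$. Therefore
\[
\partial_ta=\tfrac d2\langle\vec\kappa(p)+\vec\kappa(q),N\rangle-2\alpha=a''-\sin2\alpha-2\alpha .
\]
At the maximum, $a''\leq\Phi'(d)d''+4\Phi''(d)\cos^2\alpha$. Combining these formulas proves the inequality.
\end{proof}

\section{A Harnack inequality on evolving curves}\label{A:Harnack}

The following estimate needs no curvature bound. The proof uses the two-point method of Andrews-Clutterbuck \cite{AC}.

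\begin{lemma}\label{lem:Harnack}
Let $\gamma_t$, $t\in[0,\tau]$, be a smooth CSF of closed curves with initial length $L$, and let $\phi>0$ solve $\partial_t\phi=\phi_{ss}+\kappa^2\phi$. Then $m=\int\phi\,ds$ is constant, and
\[
\phi(\cdot,\tau)\geq\frac{m}{\sqrt{4\pi\tau}}\,e^{-L^2/(4\tau)} .
\]
\end{lemma}

\begin{proof}
Since $\partial_tds=-\kappa^2ds$, we have $\partial_t(\phi\,ds)=\phi_{ss}\,ds$. So $m$ is constant, and on the universal cover of the curve there is a function $\xi$ with $\xi_s=\phi$ and $\partial_t\xi=\xi_{ss}$. It increases by $m$ over one period. Put
\[
h(\ell,t)=\frac1{\sqrt{16\pi t}}\int_{-\ell}^{\ell}e^{-(2L-y)^2/(16t)}\,dy .
\]
Then $\partial_th=4h_{\ell\ell}$, $h_\ell>0$ and $0\leq h\leq1$. Also $h\to0$ uniformly on $[0,L]$ as $t\to0$.

For points $u\leq v$ on the cover, let $\ell$ be the arclength between them. Consider
\[
Z=\xi(v,t)-\xi(u,t)-m\,h(\ell,t)\qquad\text{on }\{0\leq\ell\leq L\}.
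\]
We have $Z\geq0$ at $t=0$ and where $\ell=0$. This also holds where $\ell=L$, because the arc then contains a full period. Let primes denote derivatives as $u$ and $v$ move apart, each with unit speed. Since $\partial_t\ell\leq0$,
\[
\partial_tZ-Z''=-m\,h_\ell\,\partial_t\ell\geq0 .
\]
By the maximum principle $Z\geq0$. Dividing by $\ell$ and letting $\ell\to0$ gives $\phi(\cdot,\tau)\geq m\,h_\ell(0,\tau)$, which is the stated bound.
\end{proof}

\end{document}
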